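\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\newcommand{\cay}{\mathbb H_{\mathbb O}^2}
\newcommand{\qh}{\mathbb H_{\mathbb H}^n}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title{A pinching theorem for manifolds with almost Spin(9) holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complete manifold of finite volume whose curvature tensor is pointwise close to that of the Cayley hyperbolic plane carries a Cayley hyperbolic metric. The pinching constant does not depend on the volume, diameter or injectivity radius. The same holds for every irreducible symmetric space of noncompact type with rank at least two and dimension at least seven. Pinching around quaternionic hyperbolic space produces a quaternionic K\"ahler metric. In infinite volume the Cayley theorem fails, and we prove a spectral gap and a one end result instead.
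\end{abstract}

\maketitle

\section*{Introduction}

Gromov and Thurston showed that the sphere theorem has no counterpart for real hyperbolic space.

\begin{thm}[\cite{GT}]
For every $N\ge4$ and $\eps>0$ there is a closed $N$-manifold with sectional curvature in $[-1-\eps,-1]$ which admits no metric of constant curvature.
\end{thm}

Manifolds with holonomy Spin(9) are locally symmetric \cite{Al,BG}, and Lam \cite{La} used their parallel 8-form to study their spectrum and ends. We ask whether this rigidity survives when the holonomy is only approximately Spin(9), or whether there are examples like those above.

Let $X$ be an irreducible symmetric space of noncompact type with curvature tensor $R_0$ at a point $o$. For a Riemannian manifold $(M,g)$ of the same dimension, put
$$\delta(g)=\sup_{x\in M}\ \min_{u}\ |u^*R_x-R_0|,$$
where $u$ runs over the linear isometries $T_oX\to T_xM$. Our main result, Theorem \ref{t:main}, says the following. \emph{Let $X$ be the Cayley hyperbolic plane $\cay$, or have rank at least $2$ and dimension at least $7$. There is $\eps>0$, depending only on $X$, such that every complete manifold of finite volume with $\delta(g)\le\eps$ is diffeomorphic to a quotient of $X$.} For $X=\qh$, $n\ge2$, the same hypothesis gives a quaternionic K\"ahler metric. In each case the new metric is uniformly close to $g$.

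The closest earlier result is due to Min-Oo and Ruh \cite{MR}. It is a pinching theorem for models of noncompact type, phrased in terms of Cartan connections, whose constant depends on the diameter. Ye \cite{Ye} and Hamenst\"adt and J\"ackel \cite{HJ} deform almost Einstein metrics to Einstein ones, under conditions that involve the size of the manifold or an integral of the error. Bamler \cite{Ba} proved a stability theorem with no such condition, but there the manifold already carries a nearby locally symmetric metric. To our knowledge, no pinching theorem with a universal constant was known for any negatively curved model of dimension at least four. Pinching of the sectional curvature alone is not enough: Aravinda and Farrell \cite{AF} constructed exotic smoothings of Cayley hyperbolic manifolds with curvature in $[-4-\eps,-1]$.

The proof has two steps, carried out in different norms. First we solve the Einstein equation in a uniform norm, which does not see the size of $M$. This uses a Liouville theorem on $X$, which we prove in rank one and take from \cite{Ba} in higher rank. Then we show that the intrinsic torsion of the Einstein metric satisfies a homogeneous differential inequality, and an $L^2$ vanishing theorem forces it to be zero.

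Our constants are not explicit. The pinching problem remains open for complex hyperbolic space and for the two higher rank spaces of dimensions 5 and 6. We also do not know whether the quaternionic K\"ahler metric obtained here must be locally symmetric.

\section{The model spaces}

All manifolds are connected and all metrics are smooth. The letters $c,C,\eps$ denote positive constants which, unless stated otherwise, depend only on $X$.

On a Riemannian manifold with orthonormal frame $\{e_i\}$, write $R_{ij}=\nabla^2_{e_i,e_j}-\nabla^2_{e_j,e_i}$ and $R_{ijkl}=\la R_{ij}e_l,e_k\ra$. Let $\omega_{ij}z=\la e_j,z\ra e_i-\la e_i,z\ra e_j$. Skew endomorphisms act on tensors as derivations. The curvature term of the Lichnerowicz Laplacian is $q(R)=-\sum_{i<j}\omega_{ij}R_{ij}$. With repeated indices summed,
\begin{equation}\label{e:q}
(q(R)T)_{i_1\dots i_k}=\sum_s\ric_{i_sa}T_{\dots a\dots}-\sum_{s\ne t}R_{i_sai_tb}T_{\dots a\dots b\dots},
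\end{equation}
where $a$ and $b$ occupy the places $s$ and $t$.

Let $N=\dim X$, and define $\kappa>0$ by $\ric_X=-\kappa g_X$. On all tensor bundles we use the operator
$$L=\nabla^*\nabla+q(R)+2\kappa .$$

Write $X=G/K$, where $G$ is the full isometry group, and $\fg=\fk\oplus\fp$. Then $K$ is the stabilizer of $R_0$ in $O(\fp)$, and $R_0(x,y)=-\ad[x,y]$. The image of the curvature operator $R_0$ is $\fk$. Let $B$ be the multiple of the Killing form that equals the metric on $\fp$, and give $\fk$ the inner product $-B$. If $\{k_a\}$ is an orthonormal basis of $\fk$, then $[e_i,e_j]=\sum_a\la k_ae_j,e_i\ra k_a$. Hence
\begin{equation}\label{e:cas}
-\sum_{i<j}\omega_{ij}\otimes(R_0)_{ij}=\sum_ak_a\otimes k_a .
\end{equation}
In particular $q(R_0)=-C_\fk$, where $C_\fk=-\sum k_a^2$ is the Casimir operator, and $C_\fk=\kappa$ on $\fp$.

We normalize $\cay$ and $\qh$ to have sectional curvature in $[-4,-1]$. Then $\kappa=36$ and $\kappa=4n+8$, respectively. The distance from $o$ satisfies
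$$\Delta r=14\coth2r+8\coth r,\qquad \Delta r=6\coth 2r+(4n-4)\coth r .$$
So $\Delta r\ge\nu$ and geodesic spheres have area at most $Ce^{\nu r}$, where $\nu=22$ and $\nu=4n+2$, respectively.

On $k$-forms with values in the tangent bundle, define
$$H(R)=\kappa-\sum_{i<j}\omega_{ij}\otimes R_{ij}.$$
This is the algebraic term in the formula of Matsushima and Murakami \cite{MM}. Positivity statements like the next one go back to Raghunathan \cite{Ra} and are also used in \cite{MR}.

\begin{lem}\label{l:H}
If $N\ge7$, then $H(R_0)$ is positive definite on $\Lambda^k\fp\otimes\fp$ for $k=1,2$.
\end{lem}

\begin{proof}
Let $E_i$ and $I_i$ be exterior and interior multiplication by $e_i$. The operators $a_i=\ad e_i$ are symmetric on $\fg$, and $\sum a_i^2=-\ric_X=\kappa$ on $\fp$. Put $\partial=\sum E_i\otimes a_i$. On $\Lambda^k\fp\otimes\fp$ we have
$$\partial\partial^*+\partial^*\partial=\sum_i1\otimes a_i^2+\sum_{i,j}E_iI_j\otimes[a_i,a_j]=H(R_0).$$
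So $H(R_0)\ge0$.

Complexify, and decompose $\Lambda^k\fp_\C$ and $\fp_\C$ into irreducible $\fk$-modules. On the tensor product of two summands, (\ref{e:cas}) gives
$$H(R_0)=\kappa+\tfrac12\,(C_\fk\otimes1+1\otimes C_\fk-C_\fk).$$
The last Casimir operator takes its largest eigenvalue on the product of the highest weight vectors. Thus, if $H(R_0)$ has a kernel, then $\partial(\alpha\otimes v)=0$ for some nonzero $\alpha\in\Lambda^k\fp_\C$ and $v\in\fp_\C$. This means $\sum(e_i\wedge\alpha)\otimes[e_i,v]=0$. Pairing the second factor with $y\in\fk_\C$ gives $[v,y]\wedge\alpha=0$. Therefore
$$\dim[v,\fk_\C]\le k\le2 .$$
The maps $\ad v:\fk_\C\to\fp_\C$ and $\ad v:\fp_\C\to\fk_\C$ are transposes up to sign. So the adjoint orbit of $v$ in $\fg_\C$ has dimension at most 4.

A nonzero adjoint orbit in a complex simple Lie algebra has dimension at least that of the minimal nilpotent orbit. This is $2l$ for $A_l$ and $C_l$, $4l-4$ for $B_l$, $4l-6$ for $D_l$, and at least 6 for the exceptional algebras \cite{CM}. If $\fg_\C$ is simple, it must be $A_1$, $A_2$ or $C_2$, and then $N\le6$. Otherwise $\fg_\C=\mathfrak s\oplus\mathfrak s$ and $v=(v',-v')$. Then $\mathfrak s=A_1$ and $N=3$.
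\end{proof}

\begin{lem}\label{l:m}
Let $X=\cay$ or $X=\qh$ with $n\ge2$, and let $\fm\subset\fk$ be the stabilizer of a unit vector of $\fp$. The Casimir operator $C_\fm$, taken with respect to $-B$, satisfies $C_\fm\le2\kappa-8$ on $\fp\otimes\fp$.
\end{lem}

\begin{proof}
It suffices to evaluate $C_\fm$ at the sums of two highest weights of $\fp$.

For $\cay$, the standard Casimir operator of $\mathfrak{spin}(9)$ equals 9 on $\fp=\R^{16}$. So $C_\fk$ is 4 times the standard one. The algebra $\fm=\mathfrak{spin}(7)$ is the image of the standard $\so(7)\subset\so(8)$ under triality, which preserves the inner product. Also $\fp=\R\oplus\R^7\oplus\R^8$. At the weights $(2,0,0)$, $(\frac32,\frac12,\frac12)$ and $(1,1,1)$ we get $C_\fm=56$, $49$ and $48$, whereas $2\kappa-8=64$.

For $\qh$, the standard Casimir operator of $\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)$ equals $(2n+1)+3$ on $\fp$. So $C_\fk$ is twice the standard one. Here $\fm=\mathfrak{sp}(n-1)\oplus\mathfrak{sp}(1)$, with the second summand embedded diagonally, and
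$$\fp_\C=\C\oplus S^2\C^2\oplus(E\otimes\C^2),\qquad E=\C^{2n-2}.$$
The first summand of $\fm$ contributes $4n-2$ on $E$ and $8n$ on $S^2E$. The second contributes $j(j+2)$ on $S^j\C^2$. On $S^4\C^2$, $E\otimes S^3\C^2$ and $S^2E\otimes S^2\C^2$ we get $24$, $4n+13$ and $8n+8$, whereas $2\kappa-8=8n+8$.
\end{proof}

For real hyperbolic space, $C_\fm$ attains the value $2\kappa$. This is where our argument distinguishes $\cay$ from the setting of \cite{GT}.

\section{Manifolds with pinched curvature}

We begin with two identities. If $\ric=-\kappa g$, then $R$ is divergence free, and the standard formula for the Laplacian of the curvature \cite{Ha} reads
\begin{equation}\label{e:ham}
\nabla^*\nabla R=Q(R)+2\kappa R,
\end{equation}
where
$$Q(R)_{ijkl}=R_{ijab}R_{klab}+2R_{iakb}R_{jalb}-2R_{ialb}R_{jakb}.$$
For every algebraic curvature tensor $T$ we also have
\begin{equation}\label{e:dQ}
q(R)T=-4\kappa T-dQ_R(T).
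\end{equation}
Indeed, in the last sum of (\ref{e:q}), the pairs of places $\{1,2\}$ and $\{3,4\}$ give the derivative of the first term of $Q$, by the first Bianchi identity. The pairs $\{1,3\},\{2,4\}$ give that of the second term, and $\{1,4\},\{2,3\}$ give that of the third.

Now let $(M,g)$ be complete with $\delta(g)$ small. Its curvature is bounded and its sectional curvature is at most $\delta(g)$. So $\exp_x$ is an immersion on the ball of radius $\pi/\sqrt{\delta(g)}$. Let $\tilde B_x(r)$ be the ball of radius $r$ in $T_xM$ with the pulled back metric. Its injectivity radius at the center is $r$. Fix $p=2N$. The balls $\tilde B_x(2)$ are covered by harmonic charts of uniform size, in which the metric is uniformly bounded in $W^{2,p}$ \cite{An}.

For a tensor field $h$, put
$$\|h\|_k=\sup_{x\in M}\sum_{j\le k}\|\nabla^jh\|_{L^p(\tilde B_x(1))},\qquad k=0,2 .$$
The Sobolev and Calder\'on--Zygmund inequalities in these charts give
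\begin{equation}\label{e:cz}
\sup(|h|+|\nabla h|)\le C\|h\|_2,\qquad \|h\|_2\le C\big(\|\nabla^*\nabla h\|_0+\sup|h|\big).
\end{equation}

\begin{lem}\label{l:limit}
Let $(M_i,g_i)$ be complete with $\delta(g_i)\to0$, and let $x_i\in M_i$. For some $r_i\to\infty$, a subsequence of $\tilde B_{x_i}(r_i)$ converges in the pointed $W^{2,p}_{\rm loc}$ topology to a complete manifold which is locally isometric to $X$.
\end{lem}

\begin{proof}
By the compactness theorem in \cite{An}, a subsequence converges in $C^{1,\alpha}_{\rm loc}$, and weakly in $W^{2,p}_{\rm loc}$, to a complete manifold $Y$. In harmonic coordinates,
$$g^{ab}\partial_a\partial_bg=-2\ric+F(g,\partial g).$$
Since $|\ric(g_i)+\kappa g_i|\le C\delta(g_i)$, the right hand sides converge locally uniformly. So $Y$ is Einstein and smooth. Subtracting the equation for the limit and using the Calder\'on--Zygmund inequality, we get strong convergence in $W^{2,p}_{\rm loc}$.

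Consequently, the curvature of $Y$ lies in the orbit $O(N)R_0$ at every point. The right hand side of (\ref{e:ham}) vanishes on this orbit, and $|R|$ is constant on it. Thus $0=\frac12\Delta|R|^2=|\nabla R|^2$, and $Y$ is locally symmetric with curvature $R_0$.
\end{proof}

\section{Two vanishing theorems}

The first result will be applied to square integrable tensors.

\begin{prop}\label{p:L2}
Suppose that $N\ge7$, $\ric=-\kappa g$ and $\delta(g)\le\eps$. Let $\eta$ be a smooth $TM$-valued $k$-form, $k=1,2$, and let $\phi$ be a Lipschitz function with compact support. Then
$$c\int_M\big(|\phi\eta|^2+|\nabla(\phi\eta)|^2\big)\le\int_M\big(\phi^2\la L\eta,\eta\ra+|\nabla\phi|^2|\eta|^2\big).$$
\end{prop}

\begin{proof}
The exterior covariant derivative $d=\sum E_i\nabla_i$ satisfies
$$dd^*+d^*d=\nabla^*\nabla-\sum_{i<j}(\omega_{ij}\otimes1)R_{ij},$$
where $R_{ij}$ acts on both factors. Hence, by the symmetry of the curvature operator,
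$$L-(dd^*+d^*d)=2\kappa-\sum_{i<j}(1\otimes\omega_{ij})R_{ij}=2\kappa+1\otimes\ric-\sum_{i<j}\omega_{ij}\otimes R_{ij}=H(R).$$
By Lemma \ref{l:H} and continuity, $H(R)\ge c$ when $\eps$ is small. So $\int\la L\psi,\psi\ra\ge c\int|\psi|^2$ for compactly supported $\psi$. We also have $\int\la L\psi,\psi\ra\ge\int(|\nabla\psi|^2-C|\psi|^2)$. Combine the two inequalities and take $\psi=\phi\eta$. Integration by parts turns $\int\la L\psi,\psi\ra$ into the stated right hand side.
\end{proof}

The second result concerns bounded tensors on $X$. In higher rank it follows from the linear estimate on which Bamler's stability theorem is based.

\begin{theorem}[\cite{Ba}]\label{t:bamler}
Suppose that $X$ is not a real or complex hyperbolic space. The heat kernel $k_s$ of $L$ on symmetric $2$-tensors satisfies $\|k_s\|_{L^1(X)}\le Ce^{-cs}$ for all $s>0$.
\end{theorem}

In rank one we give a direct argument, in the spirit of the indicial root computations of Biquard \cite{Bi}.

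\begin{prop}\label{p:liouville}
Suppose that $X$ is not a real or complex hyperbolic space, and let $t\ge0$. Every bounded symmetric $2$-tensor $h$ on $X$ with $(L+t)h=0$ vanishes.
\end{prop}

\begin{proof}
Uniqueness for bounded solutions of the heat equation gives $e^{-sL}h=e^{ts}h$. So Theorem \ref{t:bamler} implies the claim.

Here is the direct proof for $\cay$ and $\qh$. In it, constants may depend on $h$. Suppose that $h\neq0$. After a translation, $h(o)\ne0$. The tensor
$$\int_K\la k\cdot h(o),h(o)\ra\,k_*h\,dk$$
is a bounded solution which is nonzero at $o$, and its $K$-translates span a finite dimensional space. Choose a basis $\{h_j\}$ of this space which is orthonormal for a $K$-invariant inner product, and put $u=\sum|h_j|^2$. For a unit vector $y\in\fk$, the Lie derivatives satisfy $\sum|\mathcal L_yh_j|^2\le Cu$ pointwise.

Consider the point $\exp(re_1)o$, and identify its tangent space with $\fp$ by the transvection. Let $\fm$ be the stabilizer of $e_1$. Choose an orthonormal basis $y_2,\dots,y_N$ of $\fm^\perp\subset\fk$ with $(\ad e_1)^2y_i=\alpha_i^2y_i$, where $\alpha_i\in\{1,2\}$. The vectors $e_i=[y_i,e_1]/\alpha_i$ form an orthonormal basis of $e_1^\perp$, and
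$$e^{-r\ad e_1}y_i=\sinh(\alpha_ir)\,e_i+\cosh(\alpha_ir)\,y_i .$$
At our point, this gives
$$\mathcal L_{y_i}h_j=\sinh(\alpha_ir)\,\nabla_{e_i}h_j-\cosh(\alpha_ir)\,y_i\cdot h_j .$$
Therefore, for $r\ge1$,
$$\sum_j|\nabla h_j|^2\ge\sum_j\la(C_\fk-C_\fm)h_j,h_j\ra-Ce^{-r}u .$$
Since $\nabla^*\nabla h_j=(C_\fk-2\kappa-t)h_j$, Lemma \ref{l:m} yields
$$\tfrac12\Delta u\ge\sum_j\la(2\kappa-C_\fm)h_j,h_j\ra-Ce^{-r}u\ge4u$$
outside some ball.

For small $\beta>0$, the functions $e^{-(\nu+\beta)r}$ and $e^{\beta r}$ satisfy $\Delta w\le8w$ on $r\ge1$. As $u$ is bounded, the maximum principle gives $u\le Ce^{-(\nu+\beta)r}+\theta e^{\beta r}$ for every $\theta>0$. Let $\theta\to0$. Then $u$ is integrable, so each $h_j$ is in $L^2$. Proposition \ref{p:L2} with $k=1$ and cut-off functions $\phi\to1$ gives $h_j=0$, a contradiction.
\end{proof}

\section{Existence of Einstein metrics}

In this section $X$ is not a real or complex hyperbolic space, and $(M,g)$ is complete, of finite or infinite volume. Let $\mathcal W_k$ be the Banach space of symmetric 2-tensors with $\|h\|_k<\infty$.

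\begin{prop}\label{p:inverse}
If $\delta(g)\le\eps$, then $L:\mathcal W_2\to\mathcal W_0$ is invertible and $\|L^{-1}\|\le C$.
\end{prop}

\begin{proof}
Fix $T>0$ such that $q(R)+2\kappa+T\ge1$ whenever $\delta(g)\le1$. We claim that, for small $\eps$,
\begin{equation}\label{e:apriori}
\|h\|_2\le C\|(L+t)h\|_0\qquad\text{for all }h\in\mathcal W_2,\ t\in[0,T].
\end{equation}
By (\ref{e:cz}) it suffices to bound $\sup|h|$. If there is no such bound, we find $(M_i,g_i)$, $t_i\in[0,T]$, $h_i$ and $x_i\in M_i$ with
$$\delta(g_i)\to0,\quad \sup|h_i|=1,\quad |h_i(x_i)|\ge\tfrac12,\quad \|(L+t_i)h_i\|_0\to0 .$$
The norms $\|h_i\|_2$ are bounded by (\ref{e:cz}). Lift $h_i$ to the balls of Lemma \ref{l:limit}. A subsequence converges in $C^1_{\rm loc}$, and weakly in $W^{2,p}_{\rm loc}$, to a bounded nonzero solution of $(L+t)h=0$ on the limit manifold. Its lift to the universal cover $X$ contradicts Proposition \ref{p:liouville}.

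By (\ref{e:apriori}) and the method of continuity, it remains to show that $L+T$ is onto. If $f$ is bounded, solve $(L+T)h=f$ with zero boundary values on a smooth exhaustion of $M$, or on $M$ itself if it is closed. The solutions satisfy $\frac12\Delta|h|^2\ge|h|^2-|f||h|$, so $|h|\le\sup|f|$. A subsequence converges to a bounded solution on $M$, which lies in $\mathcal W_2$ by (\ref{e:cz}). For general $f\in\mathcal W_0$, apply this to the truncations $f\,1_{\{|f|\le j\}}$ and pass to a weak limit using (\ref{e:apriori}).
\end{proof}

For an Einstein metric we put
$$\sigma(g)=\delta(g)+\sup_M\big(|\nabla R|+|\nabla^2R|\big).$$

\begin{theorem}\label{t:einstein}
If $\delta(g)\le\eps$, there is a complete smooth metric $\hat g$ on $M$ with
$$\ric(\hat g)=-\kappa\hat g,\qquad |\hat g-g|+|\nabla\hat g|\le C\delta(g).$$
Moreover, $\sigma(\hat g)\to0$ as $\delta(g)\to0$, uniformly in $M$.
\end{theorem}

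\begin{proof}
For $\hat g=g+h$, let $V^k=\hat g^{ab}(\hat\Gamma^k_{ab}-\Gamma^k_{ab})$ be DeTurck's vector field. The usual computation \cite[Lemma 2.1]{Sh} gives
\begin{equation}\label{e:deturck}
2\ric(\hat g)+2\kappa\hat g-\mathcal L_V\hat g=2(\ric(g)+\kappa g)+Lh+\mathcal N(h),
\end{equation}
where
$$\mathcal N(h)=h*\nabla^2h+\nabla h*\nabla h+R*h*h .$$
Here $*$ denotes contractions whose coefficients are smooth functions of $h$. No derivative of $R$ occurs. By (\ref{e:cz}), for $h,h'$ near $0$,
$$\|\mathcal N(h)-\mathcal N(h')\|_0\le C(\|h\|_2+\|h'\|_2)\|h-h'\|_2 .$$
Also $\|\ric(g)+\kappa g\|_0\le C\delta(g)$. Proposition \ref{p:inverse} and the contraction principle give $h$ with $\|h\|_2\le C\delta(g)$ for which (\ref{e:deturck}) vanishes. The metric $\hat g$ is complete, and it is smooth by elliptic regularity.

We show that $V=0$. The contracted Bianchi identity, applied to $2\ric(\hat g)+2\kappa\hat g=\mathcal L_V\hat g$, gives $\hat\nabla^*\hat\nabla V=\ric(\hat g)V$. With all norms taken in $\hat g$,
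$$\tfrac12\hat\Delta|V|^2=|\hat\nabla V|^2+\kappa|V|^2-\la\hat\nabla_VV,V\ra\ge\big(\kappa-\tfrac14|V|^2\big)|V|^2 .$$
Since $|V|\le C\eps$, the bounded function $w=|V|^2$ satisfies
$$\hat g^{ab}\nabla_a\nabla_bw-V(w)=\hat\Delta w\ge\kappa w .$$
The metric $g$ is complete with bounded curvature. By Omori's maximum principle \cite{Om}, there is a sequence of points along which $w\to\sup w$, $\nabla w\to0$ and $\nabla^2w\le o(1)g$. Hence $\sup w=0$, and $\hat g$ is Einstein.

Finally, take any sequence $(M_i,g_i,x_i)$ with $\delta(g_i)\to0$. On the balls of Lemma \ref{l:limit}, the metrics $\hat g_i$ converge in $W^{2,p}_{\rm loc}$ to the same limit as $g_i$. They are Einstein, so the convergence is smooth in their own harmonic coordinates. The limit is locally isometric to $X$, and the points $x_i$ were arbitrary. Thus $\sigma(\hat g_i)\to0$.
\end{proof}

\section{Reduction of the holonomy}

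\begin{lem}\label{l:gradR}
If $\ric=-\kappa g$, then $L(\nabla R)=0$.
\end{lem}

\begin{proof}
Let $T$ be any tensor field. Commuting derivatives, and using that $R$ is divergence free, we get
$$(\nabla^*\nabla\,\nabla T)_k=\nabla_k(\nabla^*\nabla T)+2\sum_iR_{ki}\nabla_iT+\kappa\nabla_kT .$$
Here $R_{ki}$ acts on the indices of $T$ only. By the definition of $q$,
$$(q(R)\nabla T)_k=q(R)(\nabla_kT)-2\sum_iR_{ki}\nabla_iT-\kappa\nabla_kT .$$
Add these equations with $T=R$. By (\ref{e:ham}) and (\ref{e:dQ}), the sum is
$$\big(dQ_R(\nabla_kR)+2\kappa\nabla_kR\big)-\big(4\kappa\nabla_kR+dQ_R(\nabla_kR)\big)=-2\kappa\nabla_kR .\qedhere$$
\end{proof}

Proposition \ref{p:L2} does not apply to $\nabla R$ itself. We apply it to the component of $\nabla R$ that is tangent to the orbit of $R_0$.

\begin{theorem}\label{t:holonomy}
Suppose that $N\ge7$. Let $(M,g)$ be complete and of finite volume, with $\ric=-\kappa g$ and $\sigma(g)\le\eps$. Then $M$ carries a parallel tensor $\bar R$ with values in $O(N)R_0$ and $|R-\bar R|\le\delta(g)$. The holonomy algebra of $g$ is $\fk$.
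\end{theorem}

\begin{proof}
Write $\sigma=\sigma(g)$. The orbit $O(N)R_0$ is a compact submanifold of the space of 4-tensors. Let $\bar R_x$ be its point nearest to $R_x$. Then $\bar R$ is a smooth tensor field, and it defines a $K$-structure. We denote by $\fk\subset\so(TM)$ the bundle of its stabilizers. The tensor $W=R-\bar R$ is orthogonal to $\so(TM)\cdot\bar R$, and $|W|\le\sigma$.

There is a unique 1-form $\xi$ with values in $\fk^\perp$ such that
$$\nabla_z\bar R=\xi_z\cdot\bar R .$$
This is the intrinsic torsion. The metric connection $D=\nabla-\xi$ preserves $\bar R$. Define a bundle map $\pi$ from 4-tensors to $\so(TM)$ by $\pi(a\cdot\bar R)=a$ for $a\in\fk^\perp$, and $\pi=0$ on $(\so(TM)\cdot\bar R)^\perp$. It is $K$-equivariant, so $D\pi=0$. As $\pi(W)=0$, we also have $\pi(D_zW)=0$.

Put $\eta_z=\pi(\nabla_zR)$. From $\nabla_zR=\xi_z\cdot\bar R+D_zW+\xi_z\cdot W$ we obtain
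\begin{equation}\label{e:eta}
\eta_z=\xi_z+\pi(\xi_z\cdot W).
\end{equation}
For small $\sigma$ this gives $|\xi|\le2|\eta|\le C\sigma$, and hence $|\nabla W|\le C\sigma$. Since $\nabla_z\pi=\xi_z\cdot\pi$, differentiating (\ref{e:eta}) gives
\begin{equation}\label{e:xi}
|\xi|+|\nabla\xi|\le C(|\eta|+|\nabla\eta|).
\end{equation}

Let $\Pi=1\otimes\pi$, so that $\eta=\Pi(\nabla R)$. By Lemma \ref{l:gradR},
\begin{equation}\label{e:Leta}
L\eta=(\nabla^*\nabla\Pi)\nabla R-2\sum_i(\nabla_i\Pi)\nabla_i\nabla R+[q(R),\Pi]\nabla R .
\end{equation}
We have $|\nabla\Pi|+|\nabla^2\Pi|\le C(|\xi|+|\nabla\xi|)$. For the last term, note that $R_{ij}\cdot\bar R$ is the skew part of $\nabla^2\bar R$. So the $\fk^\perp$-component of $R_{ij}$ is bounded by $C(|\xi|+|\nabla\xi|)$. Since the curvature operator is symmetric, we can write
$$R=R'+R'',\qquad R'\in\fk\otimes\fk,\qquad |R''|\le C(|\xi|+|\nabla\xi|).$$
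The operator $q(R')$ is a sum of products of elements of $\fk$, so it commutes with $\Pi$. Now (\ref{e:xi}) and (\ref{e:Leta}) give the homogeneous inequality
$$|L\eta|\le C\sigma(|\eta|+|\nabla\eta|).$$

The tensor $\eta$ is a section of $T^*M\otimes\Lambda^2$, so we may regard it as a $TM$-valued 2-form. Apply Proposition \ref{p:L2}. For small $\sigma$, the term containing $L\eta$ can be absorbed, and we get
$$\int_M\phi^2|\eta|^2\le C\int_M|\nabla\phi|^2|\eta|^2 .$$
Take $\phi=1$ on a ball of radius $r$, with $|\nabla\phi|\le1/r$, and let $r\to\infty$. Since $\eta$ is bounded and the volume is finite, $\eta=0$. Thus $\xi=0$ and $\bar R$ is parallel.

The holonomy algebra is therefore contained in $\fk$. It contains the image of the curvature operator, whose rank is at least $\dim\fk$ because $R$ is close to $\bar R$. So it equals $\fk$.
\end{proof}

\section{The pinching theorem}

\begin{theorem}\label{t:main}
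Let $X$ be an irreducible symmetric space of noncompact type, of dimension at least $7$, which is not a real or complex hyperbolic space. There are $\eps,C>0$, depending only on $X$, with the following property. If $(M,g)$ is complete, has finite volume and satisfies $\delta(g)\le\eps$, then $M$ carries a complete Einstein metric $\hat g$ such that
$$|\hat g-g|+|\nabla\hat g|\le C\delta(g)$$
and
\begin{enumerate}
\item if $X=\cay$ or $X$ has rank at least $2$, then $(M,\hat g)$ is isometric to a quotient of $X$;
\item if $X=\qh$, then $\hat g$ is quaternionic K\"ahler.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{t:einstein} gives $\hat g$. It has finite volume, and for small $\eps$ Theorem \ref{t:holonomy} applies to it. So its holonomy algebra is $\fk$. This proves (2).

If $X$ has rank at least 2, then the restricted holonomy group is irreducible and not transitive on the unit sphere. So $\hat g$ is locally symmetric by the Berger--Simons theorem \cite{Si}. For holonomy Spin(9), local symmetry is the theorem of \cite{Al,BG}.

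It remains to identify the curvature $R$ of $\hat g$. The tensor $W=R-\bar R$ is parallel, so $q(R)W=0$, and (\ref{e:dQ}) gives $dQ_R(W)=-4\kappa W$. By (\ref{e:ham}), $Q(R)=-2\kappa R$ and $Q(\bar R)=-2\kappa\bar R$. Expanding $Q(\bar R)=Q(R)-dQ_R(W)+Q(W)$, we find $Q(W)=-2\kappa W$. Thus $|W|\le C|W|^2$, and $W=0$ for small $\eps$. The universal cover of $(M,\hat g)$ is therefore $X$.
\end{proof}

For $X=\cay$, the hypothesis can be stated in terms of the canonical 8-form.

\begin{cor}
There is $\eps>0$ with the following property. Let $M^{16}$ be complete and of finite volume, with a $\mathrm{Spin}(9)$-structure whose $8$-form $\Omega$ and scalar curvature satisfy
$$|\nabla^2\Omega|+|\mathrm{Scal}+576|\le\eps .$$
Then $M$ is diffeomorphic to a finite volume quotient of $\cay$.
\end{cor}

\begin{proof}
The stabilizer of $\Omega$ in $\so(16)$ is $\mathfrak{spin}(9)$. An algebraic curvature tensor with values in $\mathfrak{spin}(9)$ is a multiple of $R_0$ \cite{BG}. Hence the linear map $R\mapsto(R_{ij}\cdot\Omega,\ \mathrm{Scal})$ is injective, and it sends $R_0$ to $(0,-576)$. As $R_{ij}\cdot\Omega$ is the skew part of $\nabla^2\Omega$, we get $\delta(g)\le C\eps$.
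\end{proof}

Farrell and Jones \cite{FJ} found exotic smoothings of real hyperbolic manifolds with $\delta(g)$ arbitrarily small. This cannot happen for our models, including the quaternionic ones.

\begin{cor}
Let $X$ and $\eps$ be as in Theorem \ref{t:main}. If $M$ is closed, satisfies $\delta(g)\le\eps$, and is homotopy equivalent to a closed quotient $M'$ of $X$, then $M$ is diffeomorphic to $M'$.
\end{cor}

\begin{proof}
In case (1), use Mostow rigidity. In case (2), the homotopy equivalence $(M,\hat g)\to M'$ is homotopic to a harmonic map, by the theorem of Eells and Sampson. Corlette \cite{C2} proved that a harmonic map from a closed manifold with holonomy $\mathrm{Sp}(n)\mathrm{Sp}(1)$, $n\ge2$, to a manifold with nonpositive curvature operator is totally geodesic. Since the holonomy is irreducible, our map is a homothetic covering. It is an isomorphism on fundamental groups, hence a diffeomorphism.
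\end{proof}

\section{A one end result}

In this section $X=\cay$. We first show that Theorem \ref{t:main} fails in infinite volume. The examples are deformations of the cusp that appears in the splitting theorem of \cite{La}. Homogeneous Einstein deformations of $\cay$ were found by Heber \cite{He}.

\begin{prop}
For every $\eps>0$ there is a complete $16$-manifold with $\delta(g)\le\eps$ which is not diffeomorphic to any quotient of $\cay$.
\end{prop}

\begin{proof}
A surjective map $b:\Lambda^2\R^8\to\R^7$ defines a two-step nilpotent group $U_b$. Let $S_b=\R\ltimes U_b$, where $\R$ acts with weight 1 on $\R^8$ and weight 2 on $\R^7$. Give $S_b$ the left invariant metric defined by the standard inner product. Its curvature depends continuously on $b$, and $S_{b_0}=\cay$ for the octonionic bracket $b_0$.

The group $U_b$ is isomorphic to $U_{b_0}$ only if $b$ lies in the $GL_8\times GL_7$ orbit of $b_0$. This orbit is a semialgebraic set of dimension at most $113$ in a space of dimension $196$. So there is a rational $b$ outside it, arbitrarily close to $b_0$. Let $\Gamma$ be a lattice in $U_b$, and put $M=\Gamma\backslash S_b$.

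Suppose that $\Gamma$ acts freely and properly on $\cay$ by isometries. It is nilpotent and not virtually cyclic, so it preserves a horosphere. It acts cocompactly there, because its cohomological dimension is 15. By Auslander's theorem \cite{Au}, a subgroup of finite index is a lattice in $U_{b_0}$. Malcev rigidity then gives $U_b\cong U_{b_0}$, a contradiction.
\end{proof}

Two properties of Spin(9) manifolds do persist in infinite volume: Corlette's bound $\lambda_1\ge96$ for the bottom of the spectrum \cite{C1}, up to a small error, and the one end theorem of \cite{La}. We use a Matsushima type formula, as in \cite{MSY}.

\begin{theorem}
For every $\theta\in(0,1)$ there is $\eps>0$ such that a complete $16$-manifold with $\delta(g)\le\eps$ satisfies one of the following:
\begin{enumerate}
\item $M$ has finite volume and is diffeomorphic to a quotient of $\cay$;
\item $\lambda_1(M)\ge96-\theta$, and $M$ has exactly one end of infinite volume.
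\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{t:main} we may assume that the volume is infinite. Replace $g$ by the Einstein metric of Theorem \ref{t:einstein}. This changes volumes and $\lambda_1$ by factors $1+O(\eps)$, and $\delta=\delta(g)$ still tends to 0 with $\eps$.

Let $f\in C_c^\infty(M)$. Since $R$ is divergence free, integration by parts and the Ricci identity give
\begin{equation}\label{e:mats}
\int_MR_{ikjl}f_{ij}f_{kl}=\frac12\int_MR_{ikjl}R_{ikjm}f_lf_m .
\end{equation}
The Bochner formula gives
\begin{equation}\label{e:boch}
\int_M|\nabla^2f|^2=\int_M\big((\Delta f)^2+36|\nabla f|^2\big).
\end{equation}

We evaluate the curvature terms at $R_0$. The space $S^2\R^{16}$ splits into Spin(9)-modules of dimensions $1$, $9$ and $126$, on which $C_\fk=0$, $32$ and $80$. By (\ref{e:q}), the operator $h_{ij}\mapsto(R_0)_{ikjl}h_{kl}$ equals $\frac12C_\fk-36$. Its eigenvalues are $-36$, $-20$ and $4$, so
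$$(R_0)_{ikjl}h_{ij}h_{kl}\le4|h|^2-\tfrac52(\operatorname{tr}h)^2 .$$
The curvature operator of $\cay$ has trace $-288$, so it is $-8$ times the projection onto $\mathfrak{spin}(9)$. Hence $|R_0|^2=4\cdot64\cdot36$, and $\frac12(R_0)_{ikjl}(R_0)_{ikjm}=288\,g_{lm}$.

Now (\ref{e:mats}) gives
$$(288-C\delta)\int_M|\nabla f|^2\le(4+C\delta)\int_M|\nabla^2f|^2-\frac52\int_M(\Delta f)^2 .$$
Combining this with (\ref{e:boch}), we obtain
\begin{equation}\label{e:gap}
(96-C\delta)\int_M|\nabla f|^2\le\int_M(\Delta f)^2 .
\end{equation}
The Laplacian is essentially self-adjoint, so the spectrum of $-\Delta$ lies in $\{0\}\cup[96-C\delta,\infty)$. An isolated point at 0 would be an eigenvalue with a constant eigenfunction, which is impossible in infinite volume. Thus $\lambda_1\ge96-C\delta$.

Since $\lambda_1>0$, every end of infinite volume is nonparabolic \cite{LW}. If there were two such ends, $M$ would carry a nonconstant harmonic function $f$ with finite Dirichlet integral \cite{LT}. The Bochner formula with cut-off functions shows that $\nabla^2f\in L^2$. So (\ref{e:mats}) and (\ref{e:boch}), and hence (\ref{e:gap}), hold for this $f$. This forces $\nabla f=0$, a contradiction.
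\end{proof}

\begin{thebibliography}{MSY}

\bibitem[Al]{Al} D. V. Alekseevskii, \emph{Riemannian spaces with exceptional holonomy groups}, Funct. Anal. Appl. 2 (1968).

\bibitem[An]{An} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem[AF]{AF} C. S. Aravinda and F. T. Farrell, \emph{Exotic negatively curved structures on Cayley hyperbolic manifolds}, J. Differential Geom. 63 (2003).

\bibitem[Au]{Au} L. Auslander, \emph{Bieberbach's theorems on space groups and discrete uniform subgroups of Lie groups}, Ann. of Math. 71 (1960).

\bibitem[Ba]{Ba} R. H. Bamler, \emph{Stability of symmetric spaces of noncompact type under Ricci flow}, Geom. Funct. Anal. 25 (2015).

\bibitem[Bi]{Bi} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

\bibitem[BG]{BG} R. B. Brown and A. Gray, \emph{Riemannian manifolds with holonomy group Spin(9)}, in Differential Geometry, in honor of K. Yano, Kinokuniya, 1972.

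\bibitem[CM]{CM} D. H. Collingwood and W. M. McGovern, \emph{Nilpotent Orbits in Semisimple Lie Algebras}, Van Nostrand Reinhold, 1993.

\bibitem[C1]{C1} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. 102 (1990).

\bibitem[C2]{C2} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).

\bibitem[FJ]{FJ} F. T. Farrell and L. E. Jones, \emph{Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989).

\bibitem[GT]{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[HJ]{HJ} U. Hamenst\"adt and F. J\"ackel, \emph{Stability of Einstein metrics and effective hyperbolization in large Hempel distance}, arXiv preprint, 2022.

\bibitem[Ha]{Ha} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).

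\bibitem[He]{He} J. Heber, \emph{Noncompact homogeneous Einstein spaces}, Invent. Math. 133 (1998).

\bibitem[La]{La} K.-H. Lam, \emph{Spectrum of the Laplacian on manifolds with Spin(9) holonomy}, arXiv preprint, 2007.

\bibitem[LT]{LT} P. Li and L.-F. Tam, \emph{Harmonic functions and the structure of complete manifolds}, J. Differential Geom. 35 (1992).

\bibitem[LW]{LW} P. Li and J. Wang, \emph{Complete manifolds with positive spectrum}, J. Differential Geom. 58 (2001).

\bibitem[MM]{MM} Y. Matsushima and S. Murakami, \emph{On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds}, Ann. of Math. 78 (1963).

\bibitem[MR]{MR} M. Min-Oo and E. A. Ruh, \emph{Vanishing theorems and almost symmetric spaces of non-compact type}, Math. Ann. 257 (1981).

\bibitem[MSY]{MSY} N. Mok, Y.-T. Siu and S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. 113 (1993).

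\bibitem[Om]{Om} H. Omori, \emph{Isometric immersions of Riemannian manifolds}, J. Math. Soc. Japan 19 (1967).

\bibitem[Ra]{Ra} M. S. Raghunathan, \emph{Vanishing theorems for cohomology groups associated to discrete subgroups of semisimple Lie groups}, Osaka J. Math. 3 (1966).

\bibitem[Sh]{Sh} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem[Si]{Si} J. Simons, \emph{On the transitivity of holonomy systems}, Ann. of Math. 76 (1962).

\end{thebibliography}

\end{document}
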